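\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\pd}{\operatorname{pd}\nolimits}
\newcommand{\depth}{\operatorname{depth}\nolimits}
\newcommand{\Tor}{\operatorname{Tor}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Tatetor}{\operatorname{\widehat{Tor}}\nolimits}
\newcommand{\Tateext}{\operatorname{\widehat{Ext}}\nolimits}
\renewcommand{\H}{\operatorname{H}\nolimits}
\newcommand{\cx}{\operatorname{cx}\nolimits}
\newcommand{\Pic}{\operatorname{Pic}\nolimits}
\newcommand{\Ker}{\operatorname{Ker}\nolimits}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
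\numberwithin{equation}{section}

\begin{document}

\title[Vanishing patterns and rigidity]{On vanishing patterns and rigidity of homology for modules of finite complete intersection dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the sets of degrees in which stable $\Tor$ and $\Ext$ can vanish for a module of finite complete intersection dimension and complexity $c$. In particular, vanishing in $c+1$ degrees separated by arbitrary odd gaps forces vanishing in all degrees, which answers a question of Bergh. We also show that the analogous statement for ordinary $\Tor$ fails in low degrees, even over complete intersections: we construct a complete intersection of codimension four with a module of projective dimension two which is not rigid.
\end{abstract}

\maketitle

\section{Introduction}

A pair of finitely generated modules $M,N$ over a local ring $A$ is \emph{rigid} if the vanishing of $\Tor^A_n(M,N)$ for one $n\ge 1$ implies that of $\Tor^A_i(M,N)$ for all $i\ge n$. Auslander \cite{Auslander} and Lichtenbaum \cite{Lichtenbaum} proved that every pair over a regular local ring is rigid. Over a complete intersection of codimension $c$, Murthy \cite{Murthy} obtained the same conclusion from the vanishing of $c+1$ consecutive $\Tor$ modules. In degrees above $\depth A-\depth M$ the codimension can be replaced by the complexity of $M$, and it is enough that $M$ have finite complete intersection dimension (see \cite{Jorgensen1}, \cite{Jorgensen2} and \cite{AvramovBuchweitz}). For $\Ext$, Celikbas and Dao \cite[Theorem 1.2]{CelikbasDao} lowered this number to the complexity of the pair $(M,N)$.

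Bergh \cite{Bergh2} showed that the vanishing degrees need not be consecutive: if $M$ has complexity $c$, they may be $n,n+q,\dots,n+cq$ with $q$ odd. Bergh and Jorgensen \cite[Theorems 3.2 and 3.3]{BerghJorgensen} refined this in stable (co)homology. They proved that vanishing in the $c$ degrees $n,n+q,\dots,n+(c-1)q$ propagates in both directions, in steps of $q+1$. Bergh asked whether the odd gaps may be unequal, and proved that they may when $c\le 2$ \cite[Section 3]{Bergh2}. We know of no earlier answer for $c\ge 3$.

In this paper we find all the implications of this kind. We show in Section 3 that vanishing in $c$ degrees separated by arbitrary odd gaps propagates in both directions in steps of two, and that vanishing in $c+1$ such degrees forces all stable (co)homology to vanish. Both facts follow from a single rule, which also produces vanishing between the given degrees. When $N$ is finitely generated, $c$ may be taken to be the complexity of the pair, for $\Ext$ in general and for $\Tor$ over complete intersections. In Section 4 we prove that every set of integers obeying the rule is the vanishing set of a pair of modules. The main tools are the pure resolutions and supernatural sheaves of Eisenbud and Schreyer \cite{EisenbudSchreyer}.

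Murthy's theorem, unlike these results, holds in all positive degrees, and one may ask whether it too allows odd gaps. If it did, modules of finite projective dimension over complete intersections would be rigid. This is known for hypersurfaces in unramified regular local rings \cite{Lichtenbaum} and is false over general local rings \cite{Heitmann}. For complete intersections it is recorded as an open question in \cite[Question 3.2]{CelikbasWiegand}. In Section 5 we give a counterexample in codimension four.

Section 2 contains the background on complete intersection dimension and the description of stable cohomology that we use.

\section{Complete intersection dimension and stable (co)homology}

Local rings are commutative and Noetherian. Let $(A,\mathfrak m,k)$ be one, and let $M$ be a finitely generated $A$-module. For a finitely generated module $N$, the \emph{complexity} $\cx(M,N)$ is the least $c\ge 0$ such that the minimal number of generators of $\Ext^n_A(M,N)$ is $O(n^{c-1})$. One sets $\cx M=\cx(M,k)$.

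A \emph{quasi-deformation} is a diagram $A\to R\leftarrow Q$ of local homomorphisms in which $A\to R$ is flat and $R=Q/(f_1,\dots,f_r)$ for a regular sequence $f_1,\dots,f_r$. Following \cite{AvramovGasharovPeeva}, $M$ has \emph{finite CI-dimension} if $\pd_Q(R\otimes_AM)$ is finite for some quasi-deformation. Every finitely generated module over a complete intersection has this property.

Such a module has a \emph{complete resolution} $\mathbf T$, that is, an exact complex of finitely generated free modules whose dual is exact, and which agrees with a free resolution of $M$ in high degrees. For any $A$-module $N$ and $n\in\Z$, put
$$\Tatetor^A_n(M,N)=\H_n(\mathbf T\otimes_AN),\qquad \Tateext^n_A(M,N)=\H^n(\Hom_A(\mathbf T,N)).$$
These vanish when $N$ is free and commute with flat base change. They agree with ordinary $\Tor$ and $\Ext$ for $n>\depth A-\depth M$, by \cite[Theorem 1.4]{AvramovGasharovPeeva}. If $A$ is Gorenstein and $M$ is maximal Cohen-Macaulay, then dualizing $\mathbf T$ gives
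\begin{equation}\label{duality}
\Tatetor^A_n(M,N)\cong\Tateext_A^{-n-1}(M^*,N),\qquad M^*=\Hom_A(M,A).
\end{equation}
Over a Gorenstein ring, stable homology of finitely generated modules is symmetric in its two arguments \cite{ChristensenJorgensen}.

Let $S=R[\chi_1,\dots,\chi_r]$ be a polynomial ring over a commutative ring $R$. A \emph{dg $S$-module} is a cochain complex $E$ of $R$-modules on which the $\chi_i$ act as commuting chain maps of degree two. We write $\Sigma^sE$ for the shift with $\H^n(\Sigma^sE)=\H^{n+s}(E)$, and $K(\mathbf t;E)$ for the Koszul complex of $E$ on a sequence $\mathbf t$ of linear forms in the $\chi_i$. Let $\widehat E$ be the total complex of the \v Cech complex
$$\bigoplus_iE_{\chi_i}\to\bigoplus_{i<j}E_{\chi_i\chi_j}\to\cdots\to E_{\chi_1\cdots\chi_r},$$
whose first term has \v Cech degree zero. This construction preserves quasi-isomorphisms and commutes with forming Koszul complexes. If $\H^n(E)=0$ for $n\gg0$, then all the localizations above are acyclic, and hence so is $\widehat E$.

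Suppose that $R$ is local and that $M$ is an $R$-module with a complete resolution. A \emph{model} for $M$ is a dg $S$-module $U$, finitely generated and free as a graded $S$-module, whose degreewise $R$-dual agrees with a free resolution of $M$ in high degrees. If $R=Q/(f_1,\dots,f_r)$ as above and $\pd_QM<\infty$, then a model exists. Indeed, the construction of Shamash and Eisenbud \cite[Section 7]{Eisenbud} turns a finite $Q$-free resolution $F$ of $M$ into an $R$-free resolution whose dual is a dg $S$-module with underlying graded module $S\otimes_Q\Hom_Q(F,Q)$.

The next lemma is a form of the description of stable cohomology due to Burke and Walker \cite{BurkeWalker}.

\begin{lemma}\label{cech}
Let $U$ be a model for $M$, let $N$ be any $R$-module, and put $E=U\otimes_RN$. Then $\H^n(\widehat E)\cong\Tateext^n_R(M,N)$ for all $n\in\Z$.
\end{lemma}

\begin{proof}
As a graded $S$-module, $E$ is a finite sum of shifts of $S\otimes_RN$. Its augmented \v Cech complex therefore has cohomology only in the last place, and this cohomology is bounded above independently of $N$. Hence there is an integer $s$, independent of $N$, such that
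$$\H^n(\widehat E)\cong\H^n(E)\cong\Ext^n_R(M,N)\cong\Tateext^n_R(M,N)\qquad\text{for }n>s.$$
If $N$ is free, then $\H^n(E)=0$ for $n\gg0$, so $\widehat E$ is acyclic. Since $\widehat E$ is an exact functor of $N$, neither side of the asserted isomorphism changes when $N$ is replaced by a syzygy and $n$ by $n+1$. Repeating this brings us to the case $n>s$.
\end{proof}

We now reduce the number of operators to the complexity, by Noether normalization as in \cite[Section 5]{AvramovGasharovPeeva} and \cite{CelikbasDao}.

\begin{lemma}\label{operators}
Let $A$ be a local ring, $M$ a finitely generated $A$-module of finite CI-dimension, and $N$ an $A$-module. Suppose that $c=\cx M$, or that $N$ is finitely generated and $c=\cx(M,N)$. Then there are a faithfully flat extension $A\to R$ and a dg module $E'$ over $\Z[\mathbf t]=\Z[t_1,\dots,t_c]$ such that $K(\mathbf t;E')$ is acyclic and $\H^n(E')\cong R\otimes_A\Tateext^n_A(M,N)$ for all $n$.
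\end{lemma}

\begin{proof}
Choose a quasi-deformation with $\pd_Q(R\otimes_AM)<\infty$. After a flat local extension of $Q$, we may assume that the residue field is infinite. Flat local base change preserves complexities, so we may also assume that $A=R$. Let $U$ be a model for $M$, and put $E=U\otimes_RN$.

Suppose first that $N$ is finitely generated and $c=\cx(M,N)$. The $S$-module $H=\H(E)$ is finitely generated, and $H\otimes_Rk$ has Krull dimension $c$ (or is zero, with $c=0$). Choose linear forms $t_1,\dots,t_c\in S$ such that $(H/\mathbf tH)\otimes_Rk$ has finite length. By Nakayama's lemma, $H/\mathbf tH$ vanishes in high degrees. The Koszul homology modules of $\mathbf t$ on $H$ are finitely generated and supported on the support of $H/\mathbf tH$, so they also vanish in high degrees. Thus $K(\mathbf t;E)$ has bounded cohomology.

If instead $c=\cx M$, choose $\mathbf t$ as above for the module $k$. The dual of $K(\mathbf t;U)$ is a bounded below complex of finitely generated free modules whose homology with coefficients in $k$ is bounded. It is therefore homotopy equivalent to a bounded complex of such modules. So $K(\mathbf t;E)$ has bounded cohomology for every $N$.

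In both cases $K(\mathbf t;\widehat E)$ is acyclic, and by Lemma \ref{cech} we may take $E'=\widehat E$.
\end{proof}

\section{Vanishing of (co)homology with arbitrary gaps}

In this section we prove the vanishing theorems. They assert that the degrees in which stable (co)homology vanishes obey the following rule.

\begin{definition}\label{closed}
Let $c\ge0$. A set $Z\subseteq\Z$ is \emph{$c$-closed} if it has the following property. Let $n_0<n_1<\dots<n_c$ be integers and let $0\le j\le c$. Suppose that the gaps $n_i-n_{i-1}$ adjacent to $n_j$ are even and that all other gaps are odd. If $n_i\in Z$ for every $i\ne j$, then $n_j\in Z$.
\end{definition}

For example, a $3$-closed set containing $0,1$ and $7$ also contains $3$ and $5$. The only $0$-closed set is $\Z$. Translations and reflections of $\Z$ preserve the property of being $c$-closed.

\begin{lemma}\label{combinatorics}
Let $Z$ be $c$-closed, where $c\ge1$.
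\begin{enumerate}
\item If $Z$ contains integers $n_1<\dots<n_c$ with odd gaps, then it contains $n_1-2i$ and $n_c+2i$ for all $i\ge1$.
\item If $Z$ contains integers $n_0<\dots<n_c$ with odd gaps, then $Z=\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) consists of the cases $j=0$ and $j=c$ of the definition. In (2), part (1) shows that $Z$ contains $n_0-2i$ and $n_1-2i$ for all $i\ge0$, and so it contains every integer up to $n_0$. Given $n>n_0$, apply (1) to $c$ consecutive integers below $n_0$, the largest of which has the parity of $n$.
\end{proof}

The following lemma is due to Eisenbud and Schreyer \cite[Section 5]{EisenbudSchreyer}; see also \cite{BEKS}. We recall their construction because we need it over $\Z$. Here $\Z[\mathbf t]=\Z[t_1,\dots,t_c]$ has its standard grading.

\begin{lemma}\label{pure}
Let $c\ge1$ and $0=d_0<d_1<\dots<d_c$. There is a complex of graded modules
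$$P\colon\quad 0\to\Z[\mathbf t](-d_c)^{b_c}\to\dots\to\Z[\mathbf t](-d_1)^{b_1}\to\Z[\mathbf t](-d_0)^{b_0}\to0,$$
with all $b_l>0$, whose homology is annihilated by a power of the ideal $(\mathbf t)$.
\end{lemma}

\begin{proof}
Put $m_i=d_i-d_{i-1}-1$, and let $\PP=\PP^{m_1}_\Z\times\dots\times\PP^{m_c}_\Z$, with coordinates $u_{i0},\dots,u_{im_i}$ on the $i$th factor. The polynomial
$$(t_1+t_2z+\dots+t_cz^{c-1})\prod_{i=1}^c(u_{i0}+u_{i1}z+\dots+u_{im_i}z^{m_i})$$
in $z$ has $d_c$ coefficients. They have no common zero at which some $t_i$ is nonzero, since a product of nonzero polynomials over a field is nonzero. Let $\mathcal K$ be their Koszul complex, twisted by $\OO_\PP(d_0,\dots,d_{c-1})$. Its term in degree $p$, for $0\le p\le d_c$, is a sum of copies of
$$\OO_\PP(d_0-p,\dots,d_{c-1}-p)\otimes\Z[\mathbf t](-p).$$
If $d_{i-1}<p<d_i$, this has no cohomology, because of the $i$th factor. If $p=d_l$, its cohomology is a nonzero sum of copies of $\Z[\mathbf t](-d_l)$, concentrated in degree $m_1+\dots+m_l=d_l-l$.

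Filtering $\mathcal K$ by degree, we see that $\mathbf R\Gamma(\PP,\mathcal K)$ is obtained by successively attaching free modules $\Z[\mathbf t](-d_l)^{b_l}$ in homological degree $l$, for $l=0,\dots,c$. It is therefore represented by a complex $P$ of the stated form. Inverting any $t_i$ makes $\mathcal K$, and hence $P$, exact.
\end{proof}

We can now prove the main results of the section, beginning with cohomology.

\begin{theorem}\label{cohomology}
Let $A$ be a local ring, $M$ a finitely generated $A$-module of finite CI-dimension, and $N$ an arbitrary $A$-module. Then the set
$$\{n\in\Z\mid\Tateext^n_A(M,N)=0\}$$
is $c$-closed for $c=\cx M$. If $N$ is finitely generated, then it is $c$-closed for $c=\cx(M,N)$.
\end{theorem}

\begin{proof}
By Lemma \ref{operators}, it suffices to show that $Z=\{n\mid\H^n(E)=0\}$ is $c$-closed whenever $E$ is a dg $\Z[\mathbf t]$-module with $K(\mathbf t;E)$ acyclic. This is clear for $c=0$, so let $c\ge1$.

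For a bounded complex $P$ of finitely generated graded free $\Z[\mathbf t]$-modules, let $P\otimes E$ be the total tensor product over $\Z[\mathbf t]$, so that $\Z[\mathbf t](-d)\otimes E=\Sigma^{-2d}E$. The complexes $P$ for which $P\otimes E$ is acyclic form a triangulated subcategory, closed under twists, of the bounded derived category of finitely generated graded $\Z[\mathbf t]$-modules. By assumption it contains the Koszul complex, which resolves $\Z$. It therefore contains every $\Z/q\Z$, and hence every complex whose homology is annihilated by a power of $(\mathbf t)$.

Take a sequence as in Definition \ref{closed}, but number it in decreasing order, $n_0>\dots>n_c$. Assume that $n_l\in Z$ for all $l\ne j$. Put
$$a_l=n_l-1\ \text{ for }l<j,\qquad a_j=n_j,\qquad a_l=n_l+1\ \text{ for }l>j.$$
All the differences $a_{l-1}-a_l$ are positive and odd. Hence there are integers $0=d_0<\dots<d_c$ with $a_l=a_0+l-2d_l$. Let $P$ be the corresponding complex from Lemma \ref{pure}, and put $X_l=P_{\le l}\otimes E$ and $X_{-1}=0$. Then $X_c$ is acyclic, and
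$$\H^{a_0+i}(X_l/X_{l-1})\cong\H^{a_l+i}(E)^{b_l}\qquad\text{for all }i.$$
The assumption for $l<j$ gives $\H^{a_0+1}(X_{j-1})=0$. The assumption for $l>j$ gives $\H^{a_0-1}(X_c/X_j)=0$, and so $\H^{a_0}(X_j)=0$. The exact sequence
$$\H^{a_0}(X_j)\to\H^{n_j}(E)^{b_j}\to\H^{a_0+1}(X_{j-1})$$
now shows that $n_j\in Z$.
\end{proof}

\begin{theorem}\label{homology}
Let $A$ be a local ring, $M$ a finitely generated $A$-module of finite CI-dimension, and $N$ an arbitrary $A$-module. Then the set
$$\{n\in\Z\mid\Tatetor_n^A(M,N)=0\}$$
is $c$-closed for $c=\cx M$. If $A$ is a complete intersection and $N$ is finitely generated, then it is $c$-closed for $c=\cx(M,N)$.
\end{theorem}

\begin{proof}
Let $I$ be the injective hull of $k$. Adjunction gives
$$\Hom_A(\Tatetor^A_n(M,N),I)\cong\Tateext^n_A(M,\Hom_A(N,I)),$$
so the first statement follows from Theorem \ref{cohomology}.

For the second, we may replace $M$ by a syzygy and assume that it is maximal Cohen-Macaulay. By \cite[Theorem 5.6]{AvramovBuchweitz}, $\cx(M,N)$ is the dimension of the intersection of the support varieties of $M$ and $N$, and $M^*$ has the same variety as $M$. Thus $\cx(M^*,N)=\cx(M,N)$, and we conclude by \eqref{duality} and Theorem \ref{cohomology}.
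\end{proof}

In the two corollaries below, $A$, $M$, $N$ and $c$ are as in either case of Theorem \ref{homology}. Both hold for $\Ext$ as well, with $c$ as in either case of Theorem \ref{cohomology}. They follow at once from Lemma \ref{combinatorics}. The first contains \cite[Theorems 3.2 and 3.3]{BerghJorgensen}, in which all gaps equal $q$ and the conclusion is drawn only when $q+1$ divides $2i$.

\begin{corollary}
Suppose that $c\ge1$, and let $n_1<\dots<n_c$ be integers with odd gaps such that
$$\Tatetor^A_{n_1}(M,N)=\dots=\Tatetor^A_{n_c}(M,N)=0.$$
Then $\Tatetor^A_{n_1-2i}(M,N)=\Tatetor^A_{n_c+2i}(M,N)=0$ for all $i\ge1$.
\end{corollary}

The second answers Bergh's question, and its $\Ext$ version contains \cite[Theorem 1.2]{CelikbasDao}.

\begin{corollary}\label{berghquestion}
Let $n_0<\dots<n_c$ be integers with odd gaps. If $\Tatetor^A_{n_i}(M,N)=0$ for $0\le i\le c$, then $\Tatetor^A_n(M,N)=0$ for all $n\in\Z$. In particular, if $n_0>\depth A-\depth M$ and
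$$\Tor^A_{n_0}(M,N)=\dots=\Tor^A_{n_c}(M,N)=0,$$
then $\Tor^A_n(M,N)=0$ for all $n>\depth A-\depth M$.
\end{corollary}

\section{Realization of vanishing patterns}

We show next that no further vanishing can be deduced. Throughout this section, $k$ is a field, $c\ge1$, and
$$A=k[[x_1,\dots,x_c,y_1,\dots,y_c]]/(x_1y_1,\dots,x_cy_c),\qquad M=A/(y_1,\dots,y_c).$$
This is the example of \cite[4.1]{Jorgensen1}. The module $M$ is maximal Cohen-Macaulay of complexity $c$, and $M^*\cong M$. For a coherent sheaf $\mathcal F$ on $\PP^{c-1}_k$, put
$$\mathbb H^n(\mathcal F)=\bigoplus_{i+2j=n}\H^i(\PP^{c-1}_k,\mathcal F(j)).$$

\begin{lemma}\label{sheaves}
For every coherent sheaf $\mathcal F$ on $\PP^{c-1}_k$ and every $s\in\Z$, there is a finitely generated $A$-module $N$ with $\Tatetor^A_{s-n}(M,N)\cong\mathbb H^n(\mathcal F)$ for all $n$.
\end{lemma}

\begin{proof}
Let $G$ be the tensor product of the $c$ complexes
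$$\cdots\xrightarrow{x_i}A\xrightarrow{y_i}A\xrightarrow{x_i}A\to0.$$
It resolves $A/(x_1,\dots,x_c)$. The periodicity operators of the factors make its dual $U$ a dg module over $A[\chi]=A[\chi_1,\dots,\chi_c]$, free of rank $2^c$. The $y_i$ act as zero on $M=k[[x_1,\dots,x_c]]$, so $U\otimes_AM$ is the tensor product over $k$ of $k[\chi]$ with the Koszul cochain complex of $x_1,\dots,x_c$ on $M$. Hence it is quasi-isomorphic to $\Sigma^{-c}k[\chi]$ as a dg $k[\chi]$-module.

Choose a finitely generated graded $k[\chi]$-module $L$ with associated sheaf $\mathcal F$, and a finite graded free resolution $P$ of $L$. Let $U'$ be the total complex of $P\otimes_{k[\chi]}U$. The dual of $U'$ has a finite filtration whose quotients are shifts of $G$, so it is exact in high degrees. A shift of $U'$ is therefore a model for a maximal Cohen-Macaulay module $N'$, namely the cokernel of a high differential in this dual.

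Now $U'\otimes_AM$ is quasi-isomorphic to $\Sigma^{-c}L$, where $L$ is placed in even degrees with zero differential, and $\H^n(\widehat L)=\mathbb H^n(\mathcal F)$. By Lemma \ref{cech}, there is an integer $s'$ with $\Tateext^{n+s'}_A(N',M)\cong\mathbb H^n(\mathcal F)$ for all $n$. By \eqref{duality} and symmetry, this module is $\Tatetor^A_{-n-s'-1}(M,N'^*)$. Take for $N$ a suitable syzygy or cosyzygy of $N'^*$.
\end{proof}

\begin{theorem}\label{realization}
The following are equivalent for a set $Z\subseteq\Z$.
\begin{enumerate}
\item The set $Z$ is $c$-closed.
\item For every $n\notin Z$ there is a finitely generated $A$-module $N$ such that $\Tatetor^A_n(M,N)\ne0$ and $\Tatetor^A_z(M,N)=0$ for all $z\in Z$.
\item There is an $A$-module $N$ with $Z=\{n\mid\Tatetor^A_n(M,N)=0\}$.
\end{enumerate}
The same holds for stable cohomology.
\end{theorem}

\begin{proof}
Taking a direct sum shows that (2) implies (3), and (3) implies (1) by Theorem \ref{homology}. The last assertion follows from the first by \eqref{duality}. To prove that (1) implies (2), let $Z$ be $c$-closed and $n\notin Z$. By Lemma \ref{sheaves}, and since reflections preserve $c$-closed sets, it is enough to find a sheaf $\mathcal F$ with $\mathbb H^n(\mathcal F)\ne0$ and $\mathbb H^z(\mathcal F)=0$ for $z\in Z$. In doing so we may translate $Z$ and $n$ simultaneously.

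Give $n$ the sign $(-1)^n$, and give each $z\in Z$ the sign $-(-1)^z$. Suppose that $c+1$ elements of $Z\cup\{n\}$ had alternating signs. If $n$ were among them, then $n\in Z$ by Definition \ref{closed}; if not, then $Z=\Z$ by Lemma \ref{combinatorics}. Both are impossible, so the sign changes $e\le c-1$ times along $Z\cup\{n\}$.

For each sign change, between neighbours $u<u'$, choose the point $u+\frac12$ if $u\in Z$, and $u'-\frac12$ otherwise. Write these points as $w_1+\frac12>\dots>w_e+\frac12$. For one choice of sign, the polynomial $p(u)=\pm\prod_i(u-w_i-\frac12)$ satisfies
$$(-1)^np(n)>0,\qquad(-1)^zp(z)<0\ \text{ for }z\in Z.$$
If necessary we translate by one and replace $p(u)$ by $-p(u-1)$, so that $p$ is monic. The function $(-1)^up(u)$ has the same sign at $w_i$ and $w_i+1$, and one of these lies in $Z$, so this sign is negative. Since $p(w_i)$ has sign $(-1)^i$, we can write $w_i=2z_i+i-1$ with integers $z_1>\dots>z_e$.

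Multiplication of binary forms is a finite morphism $(\PP^1)^e\to\PP^e\subseteq\PP^{c-1}$, under which $\OO(1)$ pulls back to $\OO(1,\dots,1)$. Let $\mathcal F$ be the direct image of $\OO(-z_1-1,\dots,-z_e-1)$. This is a supernatural sheaf as in \cite[Section 6]{EisenbudSchreyer}. By the K\"unneth formula, $\H^i(\mathcal F(j))\ne0$ precisely when $0\le i\le e$ and $z_{i+1}<j<z_i$, where $z_0=\infty$ and $z_{e+1}=-\infty$. For $u=i+2j$, these inequalities say that exactly $i$ roots of $p$ exceed $u$. Thus $\mathbb H^u(\mathcal F)\ne0$ if and only if $(-1)^up(u)>0$, as required.
\end{proof}

\section{Non-rigid modules over complete intersections}

For ordinary homology, Corollary \ref{berghquestion} concerns degrees above $\depth A-\depth M$. The main result of this section shows that this restriction cannot be removed over complete intersections, even if $c$ is taken to be the codimension.

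\begin{theorem}\label{nonrigid}
There exist a local complete intersection $A$ of codimension four, a finitely generated $A$-module $M$ of projective dimension two, and an $A$-module $N$ of finite length, such that
$$\Tor^A_1(M,N)=0\qquad\text{and}\qquad\Tor^A_2(M,N)\ne0.$$
\end{theorem}

In particular, $\Tor^A_i(M,N)$ vanishes for $i=1,4,5,6,7$ but not for $i=2$, so Murthy's theorem does not allow odd gaps.

Throughout this section $k=\mathbb C$, and
$$B=k[x_i,y_{ij}\mid1\le i\le3,\ 1\le j\le2]/(f_1,f_2),\qquad f_j=\sum_ix_iy_{ij}.$$
This is a complete intersection of dimension seven, which we grade by $\deg x_i=1$ and $\deg y_{ij}=2$. Put $\mathbf x=x_1,x_2,x_3$ and $T=B/(\mathbf x)$, a polynomial ring of dimension six. The relations on $\mathbf x$ in $B$ are generated by the Koszul relations together with $z_j=(y_{1j},y_{2j},y_{3j})$ for $j=1,2$. For every $B$-module $W$ we therefore have
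\begin{equation}\label{tor1}
\Tor^B_1(T,W)\cong\H_1(\mathbf x;W)/(z_1W+z_2W),
\end{equation}
where $\H_1(\mathbf x;W)$ is Koszul homology.

The work lies in finding a nonzero module $W$ of finite length for which \eqref{tor1} vanishes. Over a one-dimensional Gorenstein domain, a pair of nonzero finite length modules with vanishing $\Tor_1$ was recently found by Pham \cite{Pham}. Our construction is different, and uses curves on a ruled surface.

Let $Y$ be a smooth projective curve of genus two, with canonical bundle $\omega$. A line bundle $\mathcal L$ of degree five embeds $Y$ in $\PP^3$. The image lies on a quadric, since $h^0(\mathcal L^2)=9<10$. Projection from a point off this quadric gives a morphism $s=(s_1,s_2,s_3)\colon Y\to\PP^2$, with $s_i\in\H^0(\mathcal L)$ linearly independent, whose fibres have length at most two. It is birational onto its image, since five is prime. Let
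$$\mathcal E=\Ker(\OO_Y^3\xrightarrow{s}\mathcal L),$$
a bundle of rank two and degree $-5$.

For a line bundle $\mathcal M$, a section of $\mathcal E\otimes\mathcal M$ is a triple $m\in\H^0(\mathcal M)^3$ with $\sum m_is_i=0$. Suppose that $m\ne0$ and that the $m_i$ are linearly dependent. After a change of coordinates we have $m_3=0$ and $m_1s_1+m_2s_2=0$. It follows that
\begin{equation}\label{dependent}
\mathcal M\cong\mathcal L(F'-F),
\end{equation}
where $F$ is a fibre of $s$ and $F'\ge0$. In particular $\deg\mathcal M\ge3$. A line bundle of degree at most two has at most two independent sections, and therefore
\begin{equation}\label{nosections}
\H^0(\mathcal E\otimes\mathcal M)=0\qquad\text{whenever }\deg\mathcal M\le2.
\end{equation}

Consider the surface
$$X=\Bigl\{(a,x)\in Y\times\PP^2\Bigm|\sum x_is_i(a)=0\Bigr\}.$$
The projection $\rho\colon X\to Y$ is the bundle of lines in $\mathcal E$, and the projection $\pi\colon X\to\PP^2$ is finite and flat of degree five. Put $\OO_X(1)=\pi^*\OO(1)$ and $C=\bigoplus_{j\ge0}\H^0(\OO_X(j))$, a graded ring containing $k[\mathbf x]$.

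\begin{lemma}\label{surface}
We have $\H^1(\OO_X(1))=0$. The ring $C/\mathbf xC$ is concentrated in degrees zero and two, where it has dimensions one and six.
\end{lemma}

\begin{proof}
For $j\ge0$ we have $\H^i(X,\OO_X(j))=\H^i(Y,\operatorname{Sym}^j\mathcal E^*)$. Thus $\H^2(\OO_X)=0$, and $\H^1(\OO_X(1))$ is dual to $\H^0(\mathcal E\otimes\omega)$, which vanishes by \eqref{nosections}. So $\pi_*\OO_X$ is $2$-regular in the sense of Castelnuovo and Mumford. Consequently $C_{j+1}=\mathbf xC_j$ for $j\ge2$, and $\H^1(\OO_X(2))=0$. Riemann-Roch now gives $\dim C_1=3$ and $\dim C_2=12$.
\end{proof}

Call a line bundle $\mathcal M$ of degree four \emph{good} if it is neither $\omega^2$ nor of the form \eqref{dependent}. Only finitely many fibres of $s$ have length two, so the bundles which are not good lie on finitely many curves in the surface $\Pic^4Y$.

Let $\mathcal M$ be good. Since $h^0(\mathcal M)=3$ and $h^0(\mathcal M\otimes\mathcal L)=8$, there is a nonzero section $m$ of $\mathcal E\otimes\mathcal M$. Its entries form a basis of $\H^0(\mathcal M)$, and $\mathcal M$ has no base points. Hence $a\mapsto(a,m(a))$ is a section of $\rho$. We call its image $D\subseteq X$ a \emph{good curve}, and note that $\OO_D(1)\cong\mathcal M$. Put
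$$W_D=\bigoplus_{j\ge0}\H^0(\OO_D(j)),$$
a graded $C$-algebra whose degree one part has basis $\mathbf x$.

\begin{lemma}\label{goodcurves}
There is a graded $k[\mathbf x]$-algebra homomorphism $B\to C$ such that $\Tor^B_1(T,W_D)=0$ for every good curve $D$.
\end{lemma}

\begin{proof}
Let $V$ be $X$ or $D$, and let $\Gamma$ be $C$ or $W_D$ accordingly. The Koszul complex of $\mathbf x$ on $\OO_V$ is exact, which gives isomorphisms
$$\H_1(\mathbf x;\Gamma)_j\cong\Ker\bigl(\H^1(\OO_V(j-3))\to\H^1(\OO_V(j-2))^3\bigr)$$
compatible with restriction from $X$ to $D$. Thus $\H_1(\mathbf x;C)_3\cong\H^1(\OO_X)\cong\H^1(\OO_Y)$ has dimension two. Choose cycles $z_1,z_2\in(C_2)^3$ representing a basis, and send the $y_{ij}$ to their entries. This defines $B\to C$.

Since $D$ is a section of $\rho$, the restriction $\H^1(\OO_X)\to\H^1(\OO_D)$ is bijective. Hence $z_1$ and $z_2$ span $\H_1(\mathbf x;W_D)_3$. For $j\ge4$ we have $\H^1(\mathcal M^{j-3})=0$, so $\H_1(\mathbf x;W_D)_j=0$. For $j\le2$, a nonzero element of $\H_1(\mathbf x;W_D)_j$ would give a line or a conic containing $\pi(D)$. The first is impossible because the $m_i$ are independent. In the second case $\mathcal M$ would be the square of a degree two pencil, that is, $\omega^2$. The lemma now follows from \eqref{tor1}.
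\end{proof}

The next lemma provides enough good curves. It uses the following theorem of Raynaud \cite[Proposition 1.6.2]{Raynaud}: if $\mathcal G$ is a semistable rank two bundle on a smooth projective curve and $\chi(\mathcal G)=0$, then $\H^0(\mathcal G\otimes\xi)=0$ for a general line bundle $\xi$ of degree zero.

\begin{lemma}\label{moving}
Let $\Delta\subset X$ be a finite set, and let $g\in C_2\setminus\mathbf xC_1$. Then there is a good curve $D$, disjoint from $\Delta$, such that the image of $g$ in $W_D/\mathbf xW_D$ is nonzero.
\end{lemma}

\begin{proof}
We show that each requirement holds for a general $\mathcal M\in\Pic^4Y$.

For $p=(a,x)\in X$, let $\mathcal E_p\subset\mathcal E$ consist of the local sections whose value at $a$ lies on the line $x$. This bundle has degree $-6$. By \eqref{nosections} it has no line subbundle of degree at least $-2$, so it is semistable. Moreover $\chi(\mathcal E_p\otimes\mathcal M)=0$. Hence $\H^0(\mathcal E_p\otimes\mathcal M)=0$ for general $\mathcal M$. If $D$ contained $p$, then $m$ would be a nonzero element of this space. So $D$ avoids $\Delta$ for general $\mathcal M$.

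For $a,a'\in Y$ with $s(a)\ne s(a')$, there is a unique $x\in\PP^2$ such that $(a,x)$ and $(a',x)$ both lie on $X$. We claim that, for general $(a,a')$, the function $g/x_1^2$ takes different values at these two points. If not, it takes equal values whenever both are defined. A general fibre of $\pi$ consists of five points whose first coordinates have distinct images under $s$, so $g/x_1^2$ is then constant on such a fibre. This gives $g=\frac15\operatorname{Tr}_\pi(g)$, which is a quadratic form in $\mathbf x$, contrary to assumption.

Take $(a,a')$ general and put $\mathcal M=\omega(a+a')$, which is then a general point of $\Pic^4Y$. Since $h^0(\mathcal M(-a-a'))=2$, we have $m(a)=m(a')$ in $\PP^2$, and this point must be $x$. Thus $D$ contains both $(a,x)$ and $(a',x)$. By the claim, $g|_D$ is not a quadratic form in $\mathbf x$.
\end{proof}

\begin{lemma}\label{finitelength}
There is a nonzero graded $B$-module $W$ of finite length with $\Tor^B_1(T,W)=0$.
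\end{lemma}

\begin{proof}
Write a bar for reduction modulo $\mathbf x$. Using Lemma \ref{moving}, we choose good curves $D_1,\dots,D_{12}$ one at a time, and put $W_i=W_{D_i}$. At each step we avoid one point of each earlier curve and all intersection points of earlier curves. The curves are then distinct, and no three have a common point. Since $\dim\overline C_2=6$, we can also arrange, by choosing $g$ at each step in the kernel obtained so far, that both maps
$$\overline C\to\bigoplus_{i=1}^6\overline W_i\qquad\text{and}\qquad\overline C\to\bigoplus_{i=7}^{12}\overline W_i$$
are injective.

For vectors $(\alpha_i,\beta_i)\in k^2$, define
$$\varphi\colon C^2\to\bigoplus_{i=1}^{12}W_i,\qquad\varphi(g,h)=\bigl((\alpha_ig+\beta_ih)|_{D_i}\bigr)_i.$$
The reduction $\overline\varphi$ is injective when $(\alpha_i,\beta_i)$ equals $(1,0)$ for $i\le6$ and $(0,1)$ for $i>6$. As $\overline C$ is finite-dimensional, $\overline\varphi$ is injective for a general choice of the vectors. Fix such a choice in which any two of the vectors are linearly independent, and let $W$ be the cokernel of $\varphi$.

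The degree zero part of $W$ has dimension ten, so $W\ne0$. Each point of $X$ lies on at most two of the curves, and the corresponding vectors are independent. Hence the map of sheaves $\OO_X^2\to\bigoplus\OO_{D_i}$ underlying $\varphi$ is surjective. By Serre vanishing, $\varphi$ is surjective in high degrees, and so $W$ has finite length.

Let $J$ be the image of $\varphi$. By Lemma \ref{goodcurves}, $\Tor^B_1(T,W)$ is the kernel of $\overline J\to\bigoplus\overline W_i$. The composition of this map with the surjection $\overline C^2\to\overline J$ is the injective map $\overline\varphi$. The kernel is therefore zero.
\end{proof}

It remains to pass to a module of finite projective dimension. We do so by dualizing a resolution, a standard device (compare \cite{Jothilingam}).

\begin{proof}[Proof of Theorem \ref{nonrigid}]
Let $A$ be the localization of $B\otimes_kB$ at its homogeneous maximal ideal. This is a complete intersection of codimension four and dimension $14$. Let $T'$ be the localization of $T\otimes_kT$, and put $W'=W\otimes_kW$, with $W$ as in Lemma \ref{finitelength}. Then $W'$ is a nonzero $A$-module of finite length, so $T'\otimes_AW'\ne0$. The K\"unneth formula gives $\Tor^A_1(T',W')=0$.

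Let $F_2\to F_1\to F_0$ be the beginning of a minimal free resolution of $T'$. Since $A$ is Cohen-Macaulay and $\dim T'=12$, the module $T'$ has grade two. Dualizing therefore gives a minimal free resolution
$$0\to F_0^*\to F_1^*\to F_2^*\to M\to0$$
of a module $M$ of projective dimension two. Put $N=\Hom_k(W',k)$. Then $F_i^*\otimes_AN\cong\Hom_k(F_i\otimes_AW',k)$, and we obtain
\begin{align*}
\Tor^A_1(M,N)&\cong\Hom_k(\Tor^A_1(T',W'),k)=0,\\
\Tor^A_2(M,N)&\cong\Hom_k(T'\otimes_AW',k)\ne0.\qedhere
\end{align*}
\end{proof}

Theorem \ref{nonrigid} gives a negative answer to the first part of \cite[Question 3.2]{CelikbasWiegand}. The second part asks whether two modules of finite projective dimension always form a rigid pair. Over complete intersections the two parts are equivalent, by an observation of Bergh \cite{Bergh1}, and we record the consequence.

\begin{corollary}
Over the ring $A$ of Theorem \ref{nonrigid}, there is a pair of finitely generated modules, both of finite projective dimension, which is not rigid.
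\end{corollary}

\begin{proof}
Since $A$ is Gorenstein, by \cite{AuslanderBuchweitz} there is an exact sequence $0\to N\to N'\to N''\to0$ of finitely generated modules with $\pd_AN'$ finite and $N''$ maximal Cohen-Macaulay. The module $N''$ is an arbitrarily high syzygy and $\pd_AM$ is finite, so $\Tor^A_i(M,N'')=0$ for $i>0$. Hence $\Tor^A_i(M,N')\cong\Tor^A_i(M,N)$ for $i>0$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{nonrigid} takes a tensor square in order to reach grade two, and this doubles the codimension. We do not know whether non-rigid modules of finite projective dimension exist over complete intersections of codimension two or three.
\end{remark}

\end{document}
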